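\documentclass[a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,mathrsfs,enumerate}
\def\C{\mathbb{C}} \def\P{\mathbb{P}} \def\N{\mathbb{N}}
\def\OO{\mathscr{O}} \def\DD{\mathscr{D}} \def\MM{\mathscr{M}}
\def\dd{\mathrm{d}}
\let\leq\leqslant \let\geq\geqslant
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{THM}{Main Theorem}

\title{Hyperbolicity of general hypersurfaces in the optimal degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Brotbek proved that general sufficiently ample hypersurfaces of a smooth projective variety are hyperbolic. Let $A$ be an ample and globally generated line bundle on a projective variety of dimension $n$. We prove that, for $d$ larger than an absolute constant, a Zariski general member of $|A^d|$ is hyperbolic if $d\geq 2n-2$, and has hyperbolically embedded complement if $d\geq 2n+1$. We also bound the codimension of the exceptional sets. All these bounds are attained by the projective space.
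\end{abstract}
\maketitle

\section{Introduction}

A complex projective variety is \emph{hyperbolic} if it receives no non-constant holomorphic map from $\C$. By Brody's theorem \cite{Bro78}, this agrees with hyperbolicity in the sense of Kobayashi. Kobayashi conjectured that general hypersurfaces of large degree $d$ in $\P^n$ are hyperbolic, as well as their complements \cite{Kob98}. Lines impose necessary conditions. Every hypersurface of degree $d\leq 2n-3$ contains one, and for $d\leq 2n$ some line meets a general hypersurface in at most two points \cite{Zai87}. On the algebraic side, the work of Clemens, Ein, Voisin and Pacienza \cite{Cle86,Ein88,Voi96,Pac04} shows that for $n\geq 6$ and $d\geq 2n-2$, all subvarieties of a very general hypersurface are of general type.

The conjecture for hypersurfaces was proved by Siu \cite{Siu15} and by Brotbek \cite{Bro17}. Brotbek's theorem applies to $|A^d|$, for any ample line bundle $A$ on any smooth projective variety $X$. For $A$ very ample it was made effective by Deng \cite{Den20} and Demailly \cite{Dem20}, with bounds superexponential in $n=\dim X$. For $X=\P^n$, B\'erczi and Kirwan \cite{BK24}, using a technique of Riedl and Yang \cite{RY22}, reached $d\geq 16(2n-3)^3(10n-11)$; see also \cite{Cad24}.

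Recently, Guo, Hou and Xie \cite{GHX26a} obtained the thresholds $2n-2$ and $2n+1$ in $\P^n$, for large $n$, for \emph{almost every} hypersurface in the sense of measure. They also computed the Hausdorff dimension of the exceptional sets. Such sets could still be Zariski dense, and they ask whether the conclusions hold on a Zariski open set \cite[\S1.8]{GHX26a}. By a different method, they proved that a general surface of degree $d\geq5$ in $\P^3$ is hyperbolic \cite{GHX26b}.\\

We answer their question in all large dimensions, and we do so in the generality of Brotbek's theorem.

\begin{THM}
There is an absolute constant $d_*$ with the following property. Let $X$ be a projective variety of dimension $n\geq2$, let $A$ and $B$ be globally generated line bundles on $X$ with $A$ ample, and let $d\geq d_*$.
\begin{enumerate}[\rm (i)]
\item If $d\geq 2n-2$, a general $H\in|A^d\otimes B|$ is hyperbolic. The exceptions lie in a Zariski closed subset of codimension at least $d-2n+3$.
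\item If $d\geq 2n+1$, then $X\setminus H$ is hyperbolically embedded in $X$ for a general $H\in|A^d|$. The exceptions lie in a Zariski closed subset of codimension at least $d-2n$.
\end{enumerate}
\end{THM}

For $X=\P^n$, $A=\OO(1)$ and $B$ trivial, lines show that both degree bounds and both codimensions are optimal (see \cite{GHX26a}). The variety $X$ may be singular, and $d_*$ depends on none of $n,X,A,B$. One expects the hyperbolicity statements to hold with $d_*=5$. We do not prove this: our constant is effective but very large, so finitely many pairs $(n,d)$ are not covered.

The Main Theorem follows from a statement on entire curves. Choose $n+1$ sections of $A$ without common zero, and let $\tau:X\to\P^n$ be the finite morphism they define.

\begin{theorem}\label{thm:curves}
Let $X,A,B$ be as above, let $d\geq\max(d_*,9n/5)$ and let $0\leq q\leq d^2/1000$. There is a Zariski closed subset $Z\subset|A^d\otimes B|$ of codimension $>q$ with the following property. Let $H\notin Z$, and let $f$ be a non-constant entire curve of finite order in $H$, or in $X\setminus H$ if $B$ is trivial. Then $\tau(f(\C))$ lies in an algebraic curve of degree at most
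\[\delta_q:=\frac{q+n+1}{0.995\,d-n-1}.\]
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be a projective variety of dimension $n\geq2$, let $A$ be ample, and set $d_n=\max(d_*,2n-2)$.
\begin{enumerate}[\rm (a)]
\item If $A^v$ is globally generated for all $v\geq v_0\geq1$, a general member of $|A^d|$ is hyperbolic for all $d\geq v_0(d_n+1)$.
\item If $X$ is smooth and $A$ is globally generated, a general member of $|K_X\otimes A^m|$ is hyperbolic for $m\geq d_n+n+1$.
\item If $A$ is very ample and $d\geq\max(d_*,9n/5)$, a general member of $|A^d|$ is hyperbolic if and only if it contains no line.
\end{enumerate}
\end{corollary}

Part (a) is Brotbek's theorem with a bound linear in $n$. For large $n$ the bound in (b) is $3n-1$, to be compared with the bound $3n+1$ conjectured by Moraga and Yeong \cite{MY24} for algebraic hyperbolicity.

Let us describe the proof. An entire curve in $H=(F=0)$ meets an auxiliary hypersurface $(G=0)$ only along the codimension two subvariety $(F=G=0)$. By counting dimensions, we construct a differential polynomial which vanishes to high order whenever a curve passes through this subvariety. If $\deg G$ is somewhat larger than $n+1$, it has too many zeros, so it vanishes along our curve. We then take its first non-vanishing derivative with respect to $F$. This derivative has as many zeros, which is absurd, unless a certain space of linear functionals on the equations is in a special position. In that case either the curve lies in a variety of bounded dimension with few moduli, or it lies on a moving line. In each situation the same construction, applied to new data, gives a contradiction, except for algebraic curves of small degree.

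Several ingredients come from earlier work. Varying the equation is the method of \cite{Cle86,Ein88,Voi96}, and differentiating jet differentials with respect to it is Siu's idea \cite{Siu15}. Lines arise in a comparable way in \cite{Voi96,Pac04,CR04}. Moving spaces of functionals containing the evaluation map, and the additivity of heights of polynomials, are central in \cite{GHX26a}. The harmonic sum in Lemma \ref{lem:count} plays the same role as in Demailly's estimates \cite{Dem11}.

Section \ref{se:tools} develops the tools, the main one being Proposition \ref{prop:key}. Section \ref{se:proof} reduces our results to a statement about differential fields, and then proves that statement.\\

Varieties are integral, and \emph{general} always refers to a non-empty Zariski open set. We write $S=\bigoplus S_j=\C[T_0,\dots,T_n]$. A \emph{generic} form is one whose coefficients are new indeterminates. Implied constants are absolute, except in the proof of Lemma \ref{lem:height}.

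\section{Differential fields and auxiliary polynomials}\label{se:tools}

\subsection{Entire curves of finite order}
Let $\MM$ be the differential field of meromorphic functions of finite order on $\C$. We call $x\in\MM^N$ \emph{admissible} if its coordinates are entire without common zero, the map $[x]:\C\to\P^{N-1}$ is non-constant, and the coordinates are polynomials whenever $[x]$ is rational. By Hadamard's factorization theorem, every non-constant point of $\P^{N-1}(\MM)$ has an admissible representative.

To treat a Zariski dense set of hypersurfaces at once, we use an ultrapower $K$ of $\MM$. Its derivation is denoted by $D$. Its field of constants $C$ is the corresponding ultrapower of $\C$, and is algebraically closed. A vector $x\in K^N$ is \emph{admissible} if almost all its components, in the sense of the ultrafilter, are. A \emph{jet polynomial of degree $\delta$} in $x$ is an element of $K$ written as a homogeneous polynomial of degree $\delta$ in the $D^sx_i$, with coefficients in $C$. The following lemma plays the role of the vanishing theorem for jet differentials.

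\begin{lemma}\label{lem:height}
Let $x\in K^N$ be admissible and let $\theta$ be a finite set of indeterminates. Let $P\in K[\theta]$ be non-zero, with coefficients that are jet polynomials of degree $\delta$. Suppose that $P$ is divisible by $\pi_1\cdots\pi_M$, where the non-zero coefficients of each $\pi_j\in K[\theta]$ are the non-zero coordinates of $x$. Then $M\leq\delta$.
\end{lemma}

\begin{proof}
Passing to a suitable component, we may replace $K$ by $\MM$. Let $\varphi$ be a non-zero coefficient of $P/(\pi_1\cdots\pi_M)$. The norm of the coefficient vector is multiplicative up to constants on complex polynomials of bounded degree. Hence $|\varphi|\leq c\|P\|\,\|x\|^{-M}$ on $\C$. Thus $\varphi$ is entire, and
\[\log|\varphi|\leq(\delta-M)\log\|x\|+O\Big(1+\sum\log^+|x_i^{(s)}/x_i|\Big),\]
where the sum is finite and involves the non-zero $x_i$. Take the mean on $|z|=r$ and let $r\to\infty$. The mean of the left hand side is bounded below, and the mean $T(r)$ of $\log\|x\|$ tends to infinity. If $x$ is polynomial, the last term has bounded mean. Otherwise its mean is $O(\log r)=o(T(r))$ by the logarithmic derivative lemma. So $\delta\geq M$.
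\end{proof}

\subsection{Spaces of linear functionals}\label{sse:functionals}
In this subsection $(K,D)$ is any differential field whose field of constants $C$ contains $\C$. Indeterminates are always killed by $D$, so that $K(\theta)$ has constants $C(\theta)$.

The ring $S$ acts on $\bigoplus S_j^*$ by contraction, $(\chi\lambda)(\psi)=\lambda(\chi\psi)$. This action extends to coefficients in $K$, on which $D$ acts. For $x\in K^{n+1}$, let $\ev_x^j\in S_j^*\otimes K$ be the evaluation at $x$. We write $\DD^s\lambda$ for the span of $\lambda,D\lambda,\dots,D^s\lambda$, and we use the same notation for subspaces. By the Wronskian criterion, $\dim\DD^s\lambda$ is the minimum of $s+1$ and the dimension of the $C$-span of the coordinates of $\lambda$.

Fix $x\in K^{n+1}$ with $x_0\neq0$ and $[x]\notin\P^n(C)$. Its Zariski closure $\Gamma_x\subset\P^n_C$ is geometrically integral, because $C$ is algebraically closed in $K$. Let $\ell$ be a generic linear form, set $\pi=\ell(x)$, and let $\OO=K[\ell]_{(\pi)}$. Since $[x]$ is not constant, $D\pi$ is a unit of $\OO$. It follows that $C(\ell)\subset\OO$.

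Let $h=h_x$ be the Hilbert function of $\Gamma_x$, and let $h'=h'_x$ be that of its generic hyperplane section. Thus $h(j)$ and $h'(j)$ are the ranks over $C(\ell)$ of the evaluation maps from $S_j\otimes C(\ell)$ to $\OO$ and to $\OO/\pi$. Both functions are non-decreasing. We recall Hopf's inequality
\begin{equation}\label{eq:Hopf}
\dim EE'\geq\dim E+\dim E'-1,
\end{equation}
valid for non-zero finite dimensional spaces of rational functions on a geometrically integral variety.

\begin{lemma}\label{lem:Hilbert}
One has $h(j-1)+h'(j)\leq h(j)\leq(j+1)h'(j)$. Moreover $h'(i+j)\geq h'(i)+h'(j)-1$, unless $\Gamma_x$ is a curve of degree $h'(i+j)$.
\end{lemma}

\begin{proof}
Multiplication by $\ell$ gives the first inequality. For the second, filter the image of $S_j\otimes C(\ell)$ in $\OO$ by the $\pi$-adic order. By B\'ezout's theorem on $\Gamma_x$, non-zero elements have order at most $j$. Differentiating $i$ times with respect to the coefficient of $T_0$ in $\ell$ embeds the $i$-th graded piece in the $0$-th one, whose dimension is $h'(j)$.

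If $\dim\Gamma_x\geq2$, the last assertion follows from Bertini's theorem and \eqref{eq:Hopf}. For a curve it is Castelnuovo's inequality $h'(i+j)\geq\min(\deg\Gamma_x,h'(i)+h'(j)-1)$ for points in uniform position \cite[Ch.~III]{ACGH85}.
\end{proof}

The next lemma is a form of the Borel invariance of generic initial ideals \cite{Gre98}.

\begin{lemma}\label{lem:Jordan}
Let $U\subset S_e^*\otimes K$ be a subspace. Let $l=l_0+\sum t_il_i$, with $l_i\in S_1$ and indeterminates $t=(t_1,\dots,t_r)$, and let $E$ be the span of $l_1,\dots,l_r$. If $\mathscr K$ is the kernel of $l$ on $U'=U\otimes K(t)$, then
\[\dim U\geq\sum_{i=0}^e\dim E^i\mathscr K.\]
\end{lemma}

\begin{proof}
One has $\dim U=\sum_i\dim(l^iU'\cap\ker l)$. Suppose that $\lambda=l^i\lambda'$ with $\lambda'\in U'$, and that $l\lambda=0$. Differentiating $l^{i+1}\lambda'=0$ gives $(i+1)l_j\lambda=-l^{i+1}\partial\lambda'/\partial t_j$. By induction, $E^i\mathscr K\subset l^iU'\cap\ker l$.
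\end{proof}

We say that $U\subset S_e^*\otimes K$ \emph{touches} $x$ if there exists
\begin{equation}\label{eq:touch}
\lambda\in U\otimes\OO\quad\text{such that}\quad\ell\lambda=0\quad\text{and}\quad\lambda\equiv\ev_x^e\pmod\pi.
\end{equation}
In that case $T_0^iU$ also touches $x$, for $i\leq e$. A \emph{chain} is a sequence of subspaces $(U_s)_{s\geq0}$ with $U_s+DU_s\subset U_{s+1}$.

\begin{lemma}\label{lem:rate}
Let $(U_s)$ be a chain in $S_e^*\otimes K$ such that $U_0$ touches $x$, and take $\lambda$ as in \eqref{eq:touch}. Let $j\leq e$ and $s<h'(j)$. Then $\dim\DD^s(T_0^{e-i}\lambda)=s+1$ for $j\leq i\leq e$, and
\[\dim U_s\geq(e-j+1)(s+1).\]
\end{lemma}

\begin{proof}
Reduction modulo $\pi$ shows that the coordinates of $T_0^{e-i}\lambda$ span a space of dimension at least $h'(i)$ over $C(\ell)$. This gives the first assertion. The second follows from Lemma \ref{lem:Jordan}, because $\ell$ kills $\DD^s\lambda\subset U_s\otimes K(\ell)$.
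\end{proof}

\subsection{Counting jet polynomials}\label{sse:count}
We return to the ultrapower $K$. Let $x\in K^N$ be admissible, with first coordinate $x_0\neq0$. A \emph{jet field} for $x$ consists of
\begin{itemize}
\item an algebraically closed field $C_0$ with $\C\subset C_0\subset C$,
\item a finitely generated extension $K_0\subset K$ of $C_0$ containing the coordinates of $x$,
\item jet polynomials $\xi_1,\dots,\xi_m\in K_0$ of positive degrees,
\end{itemize}
subject to the condition
\begin{equation}\label{eq:jetfield}
DK_0\subset K_0+K_0D\xi_1+\dots+K_0D\xi_m.
\end{equation}
This condition holds if $K_0$ is algebraic over $K'(\xi_1,\dots,\xi_m)$ for some subfield $K'$ with $DK'\subset K_0$. Indeed, $D$ then induces a $K'$-derivation $K_0\to K/K_0$.

The \emph{cost} of the jet field is $\omega=\sum\deg\xi_i$, and its \emph{size} is $v=\max(2,m,\trdeg K_0/C_0)$. Let $K_s$ be generated over $K_0$ by the $D^j\xi_i$ with $j\leq s$. Then $DK_s\subset K_{s+1}$ and $\trdeg K_s/C_0\leq v+ms$.

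Fix $k\geq1$, and a finite set $\mathscr Y\subset K_0$ of jet polynomials of positive degrees which contains the $x_i$ and the $\xi_i$. For $y\in\mathscr Y$ and $0\leq s\leq k$, assign to $D^sy/x_0^{\deg y}$ the degree $\deg y$ and the weight $s$. Let $R_{\delta,w}\subset K_k$ be the $C_0$-span of the monomials in these elements of degree $\leq\delta$ and weight $\leq w$.

The following estimate does not involve the degrees of the algebraic relations in $K_0$. This is the reason why $d_*$ will not depend on $X$.

\begin{lemma}\label{lem:count}
There is an absolute integer $c_1\geq2$ with the following property. Suppose that $k\geq v^{c_1}$ and $\trdeg K_k/C_0\geq k$. Let $d,\Omega$ be positive integers with $\Omega\geq d/4$ and $\omega\leq0.999\,\Omega$. Then there are positive integers $\delta,w,\mu,b$ such that $\delta<\mu\Omega$ and
\[b^2\dim R_{\delta,w}>100\,(\mu+\mu^2/k)\dim R_{\delta+2db,\,w+\mu}.\]
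\end{lemma}

\begin{proof}
Let $K_0'$ be the algebraic closure of $K_0$ in $K_k$. For a finite dimensional $C_0$-subspace $E\subset K_k$, set $\rk E=\dim_{K_0'}K_0'E$. We first show that for two non-zero subspaces,
\begin{equation}\label{eq:product}
\dim EE'\geq\frac{\dim E}{\rk E}\,\rk E'.
\end{equation}
Realize $K_0'\subset K_k$ by a morphism of $C_0$-varieties. Its general fibers are integral, and the restriction of $E$ to such a fiber has dimension $\rk E$. We can therefore choose successively at least $\dim E/\rk E$ general fibers $Y_1,Y_2,\dots$ and elements $\varphi_i\in E$ vanishing on $Y_1,\dots,Y_{i-1}$ but not on $Y_i$. The restriction of $\varphi_iE'$ to $Y_i$ has dimension $\rk E'$, which proves \eqref{eq:product}.

Let $Q$ be the transcendence degree of $\bigcup R_{\delta,w}$ over $C_0$, and let $Q'=\trdeg K_k/K_0$. Then
\[k-v\leq Q'\leq Q\leq Q'+v\leq v(k+1).\]
For positive rational $\delta,w$ and sufficiently divisible $M\to\infty$, the Hilbert--Serre theorem gives
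\[\dim R_{M\delta,Mw}\sim\vol(\delta,w)M^Q,\qquad\rk R_{M\delta,Mw}\sim\rk(\delta,w)M^{Q'}.\]
The functions $\vol$ and $\rk$ are positive, non-decreasing in each variable, and homogeneous of degrees $Q$ and $Q'$. Set $\varepsilon=10^{-4}$ and
\[\delta_0=\frac{(1+\varepsilon)\,\omega}{Q'+1}\sum_{s=1}^k\frac1s,\qquad\delta_1=(1+\varepsilon)\delta_0,\qquad\delta_2=(1+2\varepsilon)\delta_0.\]

We claim that $\rk(\delta_0,1)\geq\frac\varepsilon2\rk(\delta_2,1)$. By \eqref{eq:jetfield}, the space $K_0'R_{\delta,w}$ is contained in the span of the monomials of weight $\leq w$ in the $D^s\xi_i$, $1\leq s\leq k$. It contains those which also have degree $\leq\delta$. Choose a monomial order refining the weight, and consider the standard monomials for the ideal of relations among the $D^s\xi_i$ over $K_0'$. Their exponents form a finite disjoint union of translates of coordinate orthants $\N^J$, with $\max|J|=Q'$. For $|J|=Q'$, the coordinate $a_{i,s}$ has mean $1/(s(Q'+1))$ on the simplex $\{a\in\mathbb R_{\geq0}^J:\sum sa_{i,s}\leq1\}$. So the mean of the degree is at most $\delta_0/(1+\varepsilon)$. By Markov's inequality, the degree is at most $\delta_0$ on a proportion at least $\varepsilon/2$ of the simplex. The claim follows.

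Apply \eqref{eq:product} to $E=R_{M\delta_2/Q,M/Q}$ and $E'=R_{M\delta_0,M}$. For $c_1$ large we have $\delta_0+\delta_2/Q\leq\delta_1$, and $(1+1/Q)^Q\leq3$, so
\[3\vol(\delta_1,1)\geq\vol(\delta_0+\delta_2/Q,1+1/Q)\geq\tfrac\varepsilon2\,Q^{-v}\vol(\delta_2,1).\]
Hence $\log\vol(\cdot,1)$ increases on $[\delta_1,\delta_2]$ by at most a positive integer $\Lambda=O(v\log k)$. Divide this interval into $\Lambda$ equal parts and set $b=\varepsilon\delta_0/(2d\Lambda)$. We obtain a rational $\delta<\delta_2$ with $\vol(\delta+2db,1)\leq3\vol(\delta,1)$.

Set $\mu=\delta_2/\Omega$. For $c_1$ large, $Q\leq(1+\varepsilon)(Q'+1)$, so $\mu Q\leq0.9995(1+\log k)$. Consequently
\[\vol(\delta+2db,1+\mu)\leq3(1+\mu)^Q\vol(\delta,1)\leq9k^{0.9995}\vol(\delta,1).\]
On the other hand $b/\mu\geq\varepsilon/(10\Lambda)$, so $(b/\mu)^2>900k^{-0.0005}$ for $c_1$ large. It remains to multiply $(\delta,1,\mu,b)$ by a large and divisible integer.
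\end{proof}

\subsection{The auxiliary polynomial}
Keep a jet field as above, and let $F\in S_d\otimes C$. The \emph{defect} of $F$ over $C_0$ is $q=\dim S_d-\trdeg C_0(F)/C_0$. Let $\dd F\in S_d\otimes\Omega_{K/C_0}$ be obtained by taking the K\"ahler differentials of the coefficients of $F$, and define
\[U_s=\{\lambda\in S_d^*\otimes K:\ \lambda(\dd F)\in K\,\dd K_s\},\qquad U_{-1}=\{\lambda:\ \lambda(\dd F)=0\}.\]
The derivation $D$ acts on $\Omega_{K/C_0}$, commutes with $\dd$ and kills $\dd F$. So $U_{-1}$ is stable under $D$, and $(U_s)$ is a chain. Moreover $\dim U_{-1}=q$, and
\begin{equation}\label{eq:dimU}
\dim U_s\leq q+\trdeg K_s/C_0\leq q+v+ms.
\end{equation}

\begin{proposition}\label{prop:key}
Let $g,k$ be integers with $d/4\leq g\leq d-100$ and $k\geq v^{c_1}$.
\begin{enumerate}[\rm (i)]
\item Suppose that $x\in K^{n+1}$, $F(x)\in K_0$, $h_x(d)>q+k$ and $\omega\leq0.999\,g$. Then $G_0U_k$ touches $x$ for some $G_0\in S_{g-1}$.
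\item Suppose that $x=(y,y')$, where $y,y'\in K^{n+1}$ satisfy $y_0=y_1'\neq0$ and $y_1=y_0'=0$. Set $p=y+ty'\in K[t]^{n+1}$. Suppose that $F(p)\in K_0[t]$, $h_p(d)>q+k$ and $\omega\leq99g$. Then, for some $G_0\in S_{g+98}$, the kernel of $T_1-tT_0$ on $G_0U_k\otimes K(t)$ touches $p$.
\end{enumerate}
\end{proposition}

In (ii), the notions of Section \ref{sse:functionals} are taken over the differential field $K(t)$.

\begin{proof}
In case (i), set $\nu=1$, $p_1=p=x$ and $\Theta=0$. In case (ii), set $\nu=100$, $p_i=y+t_iy'$ and $\Theta=\prod_{i=1}^\nu(T_1-t_iT_0)$. In both cases $\Theta(p_i)=0$. Let $\ell_1,\dots,\ell_g$ be generic linear forms, let $G$ be their product, and let $\theta$ consist of their coefficients and of the $t_i$. The $\nu g$ polynomials $\ell_j(p_i)\in K[\theta]$ are irreducible and pairwise non-proportional.

Let $I\subset S_d\otimes\C(\theta)$ be the degree $d$ part of the ideal $(G,\Theta)$. Choose a complement $E$, and identify $E^*$ with $I^\perp$. Let $F_0\in E\otimes C(\theta)$ be the projection of $F$, and let $\Phi$ be an element of $E$ with indeterminate coordinates.

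Treating $t$ as a constant, we have
\begin{equation}\label{eq:varpi}
\ev_p^d(\dd F)=\dd(F(p))-\sum_j\frac{\partial F}{\partial T_j}(p)\,\dd(T_j(p)).
\end{equation}
Thus $\ev_p^d$ belongs to $U_0$, after extension of scalars. For $s\geq-1$, the spaces $U_{-1}+\DD^s\ev_p^d$ increase strictly as long as their dimension is less than $h_p(d)$. Hence $\ev_p^d\notin U_{-1}$ and $\dim U_k>q+k$. By \eqref{eq:dimU}, $\trdeg K_k/C_0>k$. So Lemma \ref{lem:count} applies with $\Omega=\nu g$, where we include the coefficients of $F(p)$ in $\mathscr Y$. Let $\delta,w,\mu,b$ be the resulting integers.

\smallskip
\emph{Step 1: construction.} Consider the truncated Taylor series
\[\alpha_i(\eta)=x_0^{-g}\sum_{s=0}^kD^s\big(G(p_i)\big)\frac{\eta^s}{s!},\qquad\beta_i(\eta)=x_0^{-d}\sum_{s=0}^kD^s\big(F(p_i)-\Phi(p_i)\big)\frac{\eta^s}{s!}.\]
Their coefficients of $\eta^s$ lie in $R_{d,s}\otimes C_0(\theta)[\Phi]$. We look for a polynomial $P$ in variables $Y_1,Z_1,\dots,Y_\nu,Z_\nu$, of degree $<b$ in each, with coefficients in $R_{\delta,w}\otimes C_0(\theta)[\Phi]$, such that for every $i$
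\begin{equation}\label{eq:vanishing}
P\big|_{Y_i=\alpha_i(\eta),\ Z_i=\beta_i(\eta)+\zeta\eta^{k+1}}\equiv0\pmod{\eta^\mu}.
\end{equation}
Here $\zeta$ is one more indeterminate. At most $\mu+\mu^2/k$ monomials in $\eta,\zeta$ occur modulo $\eta^\mu$. So over $C_0(\theta,\Phi)$, this is a linear system with $b^{2\nu}\dim R_{\delta,w}$ unknowns and at most
\[\nu\,b^{2\nu-2}(\mu+\mu^2/k)\dim R_{\delta+2db,\,w+\mu}\]
equations. It has a non-zero solution, in which we clear the denominators. Let $P_0(\Phi)$ be a non-zero coefficient of the homogeneous part of lowest degree of $P$ in $(Y,Z)$.

\smallskip
\emph{Step 2: the zeros of $P_0$.} Fix $\pi=\ell_j(p_i)$. Let $\OO=K[\theta]_{(\pi)}$, let $\kappa$ be its residue field, and denote reduction by a bar. As before, $D\pi$ is a unit and $C(\theta)\subset\OO$. The Taylor homomorphism
\[\gamma:\OO\to\kappa[[z]],\qquad\varphi\mapsto\sum_s\overline{D^s\varphi}\,z^s/s!\]
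preserves the valuations, turns $D$ into $d/dz$, and maps $C(\theta)$ into $\kappa$. The forms in $I$ vanish at $\bar p_i$. Let $\dot F$ be an element, with indeterminate coordinates, of the hyperplane $E'\subset E\otimes\kappa$ of forms vanishing at $\bar p_i$. We claim that
\begin{equation}\label{eq:zeros}
\gamma(P_0)(F_0+\dot F)\equiv0\pmod{z^\mu}.
\end{equation}

Extend $\gamma$ by $\Phi\mapsto F_0+\dot F$. The series $\gamma(G(p_i))$ has a simple zero at $z=0$, and $\gamma(F(p_i)-\Phi(p_i))$ vanishes there. By Taylor's formula, $\gamma(\alpha_i)$ has a root $\eta(z)\equiv-z\pmod{z^{k+1}}$. Extend $\gamma$ further by $\eta\mapsto\eta(z)$. Then $\gamma(\alpha_i)=0$ and $\gamma(\beta_i)\equiv0\pmod{z^{k+1}}$.

Next consider the differentials of $\alpha_i(0)$ and $\beta_i(0)$ in $\Omega_{K_k/C_0}\otimes\kappa$, computed with $\theta$ and $\Phi=F_0$ held fixed. The first does not vanish on the derivation $D$. Since $F-F_0\in(G,\Theta)$, the second is, up to a unit and modulo the first, the form \eqref{eq:varpi} at $p_i$. This form is non-zero because $\ev_p^d\notin U_{-1}$, and it vanishes on $D$. So the two differentials are independent.

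Take any $a_1,a_1',\dots,a_\nu,a_\nu'\in\kappa$. The field $K_k$ is formally smooth over $C_0$. By the formal implicit function theorem, $\gamma|_{K_k}$ deforms to a $C_0$-homomorphism $\gamma_\epsilon:K_k\to\kappa[[z,\dot F,\epsilon]]$ such that, with the same values of $\theta$, $\Phi$ and $\eta$,
\[\gamma_\epsilon\equiv\gamma\pmod\epsilon,\qquad\gamma_\epsilon(\alpha_i)=\epsilon a_i,\qquad\gamma_\epsilon(\beta_i)=\gamma(\beta_i)+\epsilon a_i'.\]
Apply $\gamma_\epsilon$ to \eqref{eq:vanishing}, with $\zeta=-\gamma(\beta_i)/\eta(z)^{k+1}$. We find that $z^\mu$ divides $\gamma_\epsilon(P)(\epsilon a_1,\epsilon a_1',\dots,\epsilon a_\nu,\epsilon a_\nu')$. Take the coefficient of $\epsilon^r$, where $r$ is the lowest degree occurring in $P$. Since the $a_l,a_l'$ are arbitrary, \eqref{eq:zeros} follows.

\smallskip
\emph{Step 3: differentiation with respect to the equation.} Let $P_1$ be the first non-zero homogeneous term in the expansion of $P_0(\Phi)$ at $\Phi=F_0$, and let $r$ now denote its degree. Let $\partial$ be a derivation of $K$ which is trivial on $K_k$, extended by $\partial\theta=0$. The partial derivatives of $P_0$ of order $r-1$ have coefficients in $K_k(\theta)$ and vanish at $F_0$. Applying $\partial$ to these identities shows that $P_1$ is invariant under translation by $\partial F_0$. By the definition of $U_k$, the vectors $\partial F$ span $U_k^\perp$. Therefore
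\[P_1\in\Sym^r\mathscr U,\qquad\text{where}\quad\mathscr U=(U_k\otimes\OO)\cap(I^\perp\otimes\OO)\]
is a direct summand of $E^*\otimes\OO$.

Suppose that the reduction of $\mathscr U$ does not contain $\ev_{\bar p_i}^d$. Then restriction to $E'$ is injective on $\mathscr U\otimes\kappa$, hence on its symmetric powers. By \eqref{eq:zeros}, all the coefficients of $P_1$ are then divisible by $\pi^\mu$.

These coefficients are $C(\theta)$-linear combinations of elements of $R_{\delta,w}$. Multiply a non-zero one by $x_0^\delta$ and clear the denominators in $C[\theta]$. If the above supposition held for all $\nu g$ choices of $\pi$, Lemma \ref{lem:height} would give $\mu\nu g\leq\delta$, which is false. Hence for some $\pi=\ell_j(p_i)$ there is $\lambda\in U_k\otimes\OO$ with $G\lambda=\Theta\lambda=0$ and $\lambda\equiv\ev_{p_i}^d$.

Let $G_0$ be the product of the $\ell_{j'}$ with $j'\neq j$ and of the $T_1-t_{i'}T_0$ with $i'\neq i$. Then $G_0(p_i)$ is a unit of $\OO$. The functional $G_0\lambda/G_0(p_i)$ reduces to the evaluation at $p_i$. It is killed by $\ell_j$, and in case (ii) by $T_1-t_iT_0$. To conclude, give general complex values to the indeterminates occurring in $G_0$.
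\end{proof}

\section{Proof of the main theorem}\label{se:proof}

\subsection{Setting}
All our results will be deduced from the following statement, in which $X$ does not appear.

\begin{theorem}\label{thm:core}
There is an absolute constant $d_*$ with the following property. Let $d\geq\max(d_*,9n/5)$, let $x\in K^{n+1}$ be admissible, and let $C_0$ be an algebraically closed field with $\C\subset C_0\subset C$. Let $F\in S_d\otimes C$ have defect $q\leq d^2/1000$ over $C_0$, and suppose that $F(x)$ is algebraic over $C_0(x)$. Then $\Gamma_x$ is a curve, and $h_x(d)\geq0.995\,d\deg\Gamma_x$.
\end{theorem}

\begin{proof}[Theorem \ref{thm:core} $\Rightarrow$ Theorem \ref{thm:curves}]
Let $V=H^0(X,A^d\otimes B)$. Let $\mathscr B\subset V$ be the set of non-zero sections $\sigma$ for which some curve $f_\sigma$ violates the conclusion. Suppose that its Zariski closure has a component $\Sigma$ of codimension at most $q$. Choose an ultrafilter on $\mathscr B\cap\Sigma$ containing the trace of every non-empty Zariski open subset of $\Sigma$, and form $K$ and $C$. The sections define an element $\sigma\in V\otimes C$ with $\trdeg\C(\sigma)/\C=\dim\Sigma$. The curves define a point $f\in X(K)$.

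Choose $s\in H^0(X,B)$ with $s(f)\neq0$, taking $s=1$ if $B$ is trivial. Write $V=s\,\tau^*S_d\oplus V'$, and accordingly $\sigma=s\,\tau^*F+\sigma'$. Let $C_0$ be the algebraic closure of $\C(\sigma')$. Then $F$ has defect at most $q$ over $C_0$. Let $x$ be an admissible representative of $\tau(f)$; we may assume $x_0\neq0$. Since $\tau$ is finite, the value $\varphi$ at $f$ of the rational function $\sigma'/(s\,\tau^*T_0^d)$ is algebraic over $C_0(x)$.

If almost all the curves lie in their hypersurfaces, then $F(x)=-\varphi x_0^d$. Otherwise $B$ is trivial and almost all of them avoid their hypersurfaces. Then the components of $F(x)+\varphi x_0^d$ are entire, without zeros, and bounded by multiples of $\|x\|^d$. They are thus exponentials of polynomials, and are constant when $x$ is polynomial. Rescaling $x$, which remains admissible, we arrange that $F(x)+\varphi x_0^d=1$. In both cases Theorem \ref{thm:core} applies. So there is an integer $\delta$ such that, for almost all $\sigma$, the closure of $\tau(f_\sigma(\C))$ is a curve of degree $\delta$ which imposes at least $0.995\,d\delta$ conditions on $S_d$.

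We now count parameters. This curve has geometric genus at most one. Rational curves of degree $\delta$ in $\P^n$ depend on at most $(n+1)(\delta+1)-4$ parameters, and elliptic ones on at most $(n+1)\delta$. Both numbers are at most $(n+1)(\delta+1)-3$. Above each curve there are finitely many curves $\Gamma\subset X$. Since $B$ is globally generated, the restriction of $V$ to the normalization $\tilde\Gamma$ has rank at least $0.995\,d\delta$. The restriction of $\sigma$ is zero or, by Picard's theorem, has at most two distinct zeros. Such sections on $\tilde\Gamma$ depend on at most three parameters. Every set in the ultrafilter is dense in $\Sigma$, so
\[q\geq0.995\,d\delta-(n+1)(\delta+1).\]
This means that $\delta\leq\delta_q$, contrary to the choice of the $f_\sigma$.
\end{proof}

\begin{proof}[Theorem \ref{thm:curves} $\Rightarrow$ Main Theorem]
For $d$ large, $d\geq2n-2$ implies $d\geq9n/5$. Take $q=d-2n+2$, so that $\delta_q<2$, and let $H\notin Z$.

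If $H$ is not hyperbolic, Brody's lemma provides a non-constant entire curve in $H$ with bounded derivative, hence of finite order. So $H$ contains a curve $\Gamma$ such that $\tau(\Gamma)$ is a line. Such curves depend on at most $2n-2$ parameters, and each imposes at least $d+1$ conditions on $H$. This proves (i).

If $X\setminus H$ is not hyperbolically embedded, the lemmas of Brody and Hurwitz provide a non-constant entire curve with bounded derivative in $H$ or in $X\setminus H$ \cite[\S3.6]{Kob98}. The first case has just been treated. In the second, $H$ meets the normalization of a curve $\Gamma$ as above in at most two points. This happens in codimension at least $(d+1)-3-(2n-2)=d-2n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (a), write $A^d=(A^{v_0})^{d_n}\otimes A^v$ with $v\geq v_0$. For (b), the bundle $K_X\otimes A^{n+1}$ is globally generated, by Kodaira vanishing and Castelnuovo--Mumford regularity. For (c), embed $X$ by $|A|$. By noetherianity, there are finitely many linear projections $\tau:X\to\P^n$, with centers disjoint from $X$, such that every plane misses one of the centers. Apply Theorem \ref{thm:curves} to each of them with $q=0$, so that $\delta_q<2$. An entire curve of finite order in a general $H$ is then mapped into a line by each $\tau$. Hence it lies in a line.
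\end{proof}

The rest of the paper proves Theorem \ref{thm:core}. We assume that $d$ is large and that $x_0\neq0$, and we set
\[g=\lceil0.56\,d\rceil,\qquad e=d-g+1\geq0.44\,d,\qquad e_0=\lfloor d/200\rfloor,\qquad\chi=h'_x(e_0).\]
Since $n\leq5d/9$, we have $n+1\leq0.999\,g$ and $n+2\leq0.56\,d$.

If $\Gamma_x$ is a curve of degree $\chi$, then Lemma \ref{lem:Hilbert} gives $h_x(d)\geq(d-e_0)\chi$, as required. \emph{We assume from now on that this is not the case}, and look for a contradiction. In particular $\Gamma_x$ is not a line, so $h'_x(1)\geq2$. By Lemma \ref{lem:Hilbert}, $h'_x-1$ is superadditive on $[0,e_0]$. Thus
\begin{equation}\label{eq:growth}
\chi\geq e_0+1\geq d/200,\qquad\chi\geq\tfrac12\lfloor e_0/i\rfloor\,h'_x(i)\quad(1\leq i\leq e_0).
\end{equation}

\subsection{Curves with small Hilbert function}

\begin{lemma}\label{lem:small}
Let $c_2$ be a positive integer. If $d$ is large enough in terms of $c_2$, then $\chi>d^{c_2}$.
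\end{lemma}

\begin{proof}
Suppose that $\chi\leq d^{c_2}$. Set $i=\lfloor d^{1/4}\rfloor$ and $m_0=4c_2+1$. By Lemma \ref{lem:Hilbert} and \eqref{eq:growth},
\[h_x(i)\leq(i+1)h'_x(i)=O(d^{-1/2}\chi).\]
In particular $h_x(i)<\binom{i+m_0}{m_0}$ for $d$ large. So any $m_0+1$ coordinates of $x$ satisfy a non-trivial homogeneous relation of degree $i$ over $C$, with at most $h_x(i)+1$ monomials.

If $\trdeg C_0(x)/C_0>m_0$, take such a relation among algebraically independent coordinates and adjoin its coefficients to $C_0$. This lowers the transcendence degree of $x$. After at most $n+1$ steps, we obtain an algebraically closed field $C_1\subset C$ with $\trdeg C_1(x)/C_1\leq m_0$. The defect $q_1$ of $F$ over $C_1$ satisfies
\[q_1\leq q+(n+1)(h_x(i)+1)\leq d\chi/5+O(d^{1/2}\chi)\leq d\chi/4.\]

Consider the jet field $C_1(x,F(x))$ over $C_1$, where the $\xi_j$ form a transcendence basis chosen among the coordinates of $x$. Its cost and its size are at most $m_0$. Take $k=m_0^{c_1}$. As $h_x(d)\geq(d-e_0)\chi>q_1+k$, Proposition \ref{prop:key}(i) applies. Lemma \ref{lem:rate} for the chain $(G_0U_{k+s})$, with $s=\chi-1$, and \eqref{eq:dimU} now give
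\[0.43\,d\chi\leq(e-e_0+1)\chi\leq\dim U_{k+\chi-1}\leq d\chi/4+m_0(k+\chi).\]
This fails for $d$ large.
\end{proof}

\subsection{Moving lines}
Set $j=\lfloor0.3\,d\rfloor$ and $d'=j-e_0$. For a line $L\subset\P^n_K$, let $\langle L\rangle\subset S_{d'}^*\otimes K$ be the span of the evaluations at its points. We now describe the chains which touch $x$ and grow slowly.

\begin{proposition}\label{prop:line}
Let $(V_s)$ be a chain in $S_e^*\otimes K$ such that $V_0$ touches $x$. Suppose that $\dim V_s\leq u+(n+1)s$ for all $s$, where $u$ is a positive integer with $3d^2u^2<\chi$. Then there is a line $L\subset\P^n_K$ through $[x]$ such that, for $s=2du^2$, the space $\DD^s\langle L\rangle$ has dimension at most $du^2$ modulo $T_0^{e-d'}V_{s+u}$.
\end{proposition}

\begin{proof}
Take $\lambda\in V_0\otimes\OO$ as in \eqref{eq:touch}, and write $\mathbf K=K(\ell)$.

\smallskip
\emph{Step 1: a point of the hyperplane $(\ell=0)$.} Let $M^s$ be the $S\otimes\mathbf K$-module generated by $\DD^s\lambda$. Its graded pieces are $M_i^s=S_{e-i}\DD^s\lambda\subset S_i^*\otimes\mathbf K$. Lemma \ref{lem:Jordan} gives $\dim M^s\leq u+(n+1)s$. The module $M^s/M^{s-1}$ is cyclic, and $D$ induces a surjective homomorphism from it to $M^{s+1}/M^s$. Hence the numbers $\rho_i=\dim M_i^u/M_i^{u-1}$ satisfy
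\[\sum_i\rho_i\leq\frac{\dim M^u}{u+1}\leq n+2\leq0.56\,d.\]
By Lemma \ref{lem:rate}, a $D$-stable space containing $T_0^{e-e_0}\lambda$ has dimension at least $\chi$. So $\rho_{e_0}\geq1$, and therefore $\rho_i\geq1$ for $e_0\leq i\leq e$. Since $2(e-j)+(j-e_0)\geq0.575\,d$, we have $\rho_i=1$ for some $i$ with $j\leq i<e$. Macaulay's bound for the Hilbert function of a cyclic module \cite[Theorem 4.2.10]{BH93} then gives $\rho_i=1$ for all $e_0\leq i\leq j$.

The linear forms which kill $M_j^u/M_j^{u-1}$ form a hyperplane of $S_1\otimes\mathbf K$. They are thus the forms vanishing at some non-zero $p\in\mathbf K^{n+1}$. It follows that for each $s\geq u$, there are generators $\mu_i$ of the vector spaces $M_i^s/M_i^{s-1}$, for $i\leq j$, such that
\begin{equation}\label{eq:eigen}
l\mu_i=l(p)\mu_{i-1}\qquad(l\in S_1\otimes\mathbf K,\ e_0<i\leq j).
\end{equation}
Since $\ell$ kills $M^s$, we have $\ell(p)=0$. In particular $[p]$ is not defined over $K$.

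Choose $\psi\in S_{e_0}\otimes\mathbf K$ which kills $M_{e_0}^{u-1}$ but not $M_{e_0}^u$. Then $\psi M^{u-1}=0$ and $\psi M_j^u\neq0$. By \eqref{eq:eigen}, $\psi M_j^u$ is killed by all linear forms vanishing at $p$. So it is spanned by the evaluation at $p$, and
\begin{equation}\label{eq:evp}
\ev_p^{d'}\in M_{d'}^u.
\end{equation}

\smallskip
\emph{Step 2: varying $\ell$.} Let $W\subset V_0$ be the smallest $K$-subspace such that $\lambda\in W\otimes\mathbf K$. It is spanned by at most $u$ specializations of $\lambda$ at general complex values of $\ell$. Reduction modulo $\pi$ shows that $\ev_x^e\in W$. Set $W_i^s=S_{e-i}\DD^sW$. Specialization commutes with $D$ and $S$, so $W_i^s$ is the smallest $K$-subspace whose extension contains $M_i^s$.

Let $e_0\leq i\leq j$ and $u\leq s\leq3du^2$. By Step 1, $\dim M_i^s\leq(n+2)u+s\leq du+s$. The subspace $T_0^{e-i}\DD^s\lambda$ of $M_i^s$ has dimension $s+1$ by Lemma \ref{lem:rate}, and it lies in $T_0^{e-i}V_s\otimes\mathbf K$. Summing over the specializations, we obtain
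\begin{equation}\label{eq:bounded}
\dim\,(W_i^s+T_0^{e-i}V_s)/T_0^{e-i}V_s\leq du^2.
\end{equation}

\smallskip
\emph{Step 3: the line.} Take $s=2du^2$ and set $N_i=W_i^s/W_i^{s-1}$. By \eqref{eq:bounded}, $\dim W_i^s\leq(n+2)s<\chi$ for $e_0\leq i\leq j$. The increments of $\dim W_j^s$ are non-increasing in $s$, so $\dim N_j\leq n+2$. The space $W_i^{s-1}$ contains $\ev_x^i$ and has dimension less than $h_x(i)$, so it is not stable under $D$. In particular $N_{e_0}\neq0$.

The image of $\mu_i$ in $N_i\otimes\mathbf K$ lies in no proper subspace defined over $K$. Evaluation on it therefore identifies $N_i^*$ with a $K$-subspace $E_i\subset\mathbf K$. Let $\Pi$ be the $K$-span of the coordinates of $p$. Then $\dim\Pi\geq2$, and $\Pi E_{i-1}\subset E_i$ by \eqref{eq:eigen}. Since $2(j-e_0)>n+2$, there is an $i$ with $e_0<i\leq j$ and $\dim E_i\leq\dim E_{i-1}+1$. By \eqref{eq:Hopf},
\[\dim\Pi=2\qquad\text{and}\qquad E_i=\Pi E_{i-1}.\]
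The first equality says that $[p]$ is a generic point of a line $L$ defined over $K$. By \eqref{eq:eigen}, the linear forms vanishing on $L$ kill $N_i$. The second equality says that no non-zero element of $N_i$ is killed by all linear forms.

Let $a\geq1$ be minimal with $D^a\ev_x^i\notin W_i^{s-1}$. Then $D^a\ev_x^i$ defines a non-zero element of $N_i$. If $l\in S_1\otimes K$ vanishes at $x$, the Leibniz rule gives
\[l\,D^a\ev_x^i\in\DD^{a-1}\ev_x^{i-1}=T_0\DD^{a-1}\ev_x^i\subset W_{i-1}^{s-1}.\]
So this element is killed by the linear forms vanishing at $x$, as well as by those vanishing on $L$. These cannot span $S_1\otimes K$, hence $[x]\in L$.

Finally, \eqref{eq:evp} gives $\langle L\rangle\subset W_{d'}^u$. Thus $\DD^s\langle L\rangle\subset W_{d'}^{s+u}$, and \eqref{eq:bounded} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:core}}
The integers $k,u,s,s',v,k'$ introduced below are all bounded by $d^c$, for an absolute integer $c$ determined by $c_1$. By Lemma \ref{lem:small}, we may assume that $\chi>d^{2c+5}$.

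Consider the jet field $K_0=C_0(x,F(x))$, where the $\xi_i$ are the $n+1$ coordinates of $x$. Its cost and its size equal $n+1$. Take $k=(n+1)^{c_1}$. Since $h_x(d)\geq\chi>q+k$, Proposition \ref{prop:key}(i) provides $G_0$ such that $G_0U_k$ touches $x$. By \eqref{eq:dimU}, Proposition \ref{prop:line} applies to $V_s=G_0U_{k+s}$, with $u=q+(n+1)(k+1)$. Let $L$ be the resulting line. We are going to apply Proposition \ref{prop:key}(ii) to it.

After renumbering $T_1,\dots,T_n$, the forms $T_0,T_1$ are independent on $L$. So $L$ is spanned by vectors $y,y'$ with $y_0=y_1'\neq0$ and $y_1=y_0'=0$. The line $L$ is not constant, because $\Gamma_x$ is not a line. Multiplying by a common factor, we may thus assume that $(y,y')$ is admissible. Set $p=y+ty'$.

A form of degree $e_0$ which vanishes at $y+ay'$ for $e_0+1$ complex values of $a$ vanishes at $x$. Each value imposes at most $h_p(e_0)$ conditions on $S_{e_0}\otimes C$. With Lemma \ref{lem:Hilbert}, this gives
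\begin{equation}\label{eq:hp}
h_p(d')\geq h'_p(e_0)\geq\frac{h_p(e_0)}{e_0+1}\geq\frac{h_x(e_0)}{(e_0+1)^2}>d^{2c+3}.
\end{equation}

Set $G_1=T_0^{e-d'}G_0$. Using a complement of $G_1S_{d'}$ in $S_d$, write $F=F_1+G_1F'$ with $F'\in S_{d'}\otimes C$. Let $C_1$ be the algebraic closure of $C_0(F_1)$. Then $F'$ has defect at most $q$ over $C_1$. Write
\[F'(p)=\sum_{i=0}^{d'}\varphi_it^i.\]
The $\varphi_i$ are jet polynomials of degree $d'$ in $(y,y')$. Set $s=2du^2$ and $s'=s+u+k$. Let $E$ be the field generated over $C_1$ by the derivatives of order $\leq s'$ of the coordinates of $y$ and $y'$. We claim that
\begin{equation}\label{eq:trdeg}
\trdeg E\big(D^a\varphi_i:\ a\leq s,\ i\leq d'\big)/E<3(s+1).
\end{equation}

To see this, we compute in $\Omega_{K/E}$. There $\dd F=G_1\dd F'$, and $\dd D^a(F'(p))=(D^a\ev_p^{d'})(\dd F')$ for $a\leq s$. The functionals in $G_1U_{s'}$ map $\dd F'$ into $K\,\dd K_{s'}$. By Proposition \ref{prop:line}, the $\dd D^a\varphi_i$ therefore span a space of dimension at most $du^2$ modulo $K\,\dd K_{s'}$.

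Now $x=(x_0/y_0)y+(x_1/y_0)y'$, and $K_{s'}$ is algebraic over the field generated over $C_0$ by the derivatives of order $\leq s'$ of $x$. So $K\,\dd K_{s'}$ has dimension at most $2(s'+1)$ in $\Omega_{K/E}$. As $2(s'+1)+du^2<3(s+1)$, the claim follows.

By \eqref{eq:trdeg}, there is an $a\leq s$ such that the $D^a\varphi_i$ have transcendence degree at most two over the field generated by $E$ and the lower derivatives of the $\varphi_i$. Let $\tilde K_0$ be generated over $E$ by the derivatives of order $\leq a$ of the $\varphi_i$. Take for the $\xi$'s the coordinates of $D^{s'}y$ and $D^{s'}y'$, together with at most two of the $D^a\varphi_i$. The remark following \eqref{eq:jetfield} applies, with $K'$ generated over $C_1$ by the derivatives of $y,y'$ of order $<s'$ and those of the $\varphi_i$ of order $<a$. So $\tilde K_0$ is a jet field for $(y,y')$ over $C_1$, with
\[m\leq2n+4,\qquad\omega\leq2n+2+2d'\leq2d,\qquad v\leq3d(s'+1).\]

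Let $(\tilde U_r)$ be the chain associated with this jet field and with $F'$. Take $g'=\lceil d'/3\rceil$ and $k'=\max(v,d)^{c_1}$. Then $\omega\leq99g'$, and $h_p(d')>q+k'$ by \eqref{eq:hp}. Let $G_2$ be the form given by Proposition \ref{prop:key}(ii), and let $\mathscr K_r$ be the kernel of $T_1-tT_0$ on $G_2\tilde U_{k'+r}\otimes K(t)$. These kernels form a chain in degree $e'=d'-g'-98$, and $\mathscr K_0$ touches $p$. Note that $e'-e_0\geq0.19\,d$.

Apply Lemma \ref{lem:Jordan} to the form $T_1-tT_0$, and then Lemma \ref{lem:rate} to each of the chains $(T_0^i\mathscr K_r)$. The latter is allowed for $r=k'$ by \eqref{eq:hp}. We get
\[\dim\tilde U_{2k'}\geq\sum_{i=0}^{e'-e_0}\dim T_0^i\mathscr K_{k'}\geq\sum_{i=0}^{e'-e_0}(e'-i-e_0+1)(k'+1)\geq\frac{d^2k'}{100}.\]
On the other hand, \eqref{eq:dimU} gives
\[\dim\tilde U_{2k'}\leq q+v+2(2n+4)k'\leq(4n+10)k'.\]
For $d$ large these two estimates are incompatible. This proves Theorem \ref{thm:core}.\qed

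\end{document}
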